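\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\vac}{|0\rangle}
\newcommand{\Zex}{Z^{\rm ex}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Classification of irreducible modules\\ of the simple quotients of $\W_{1+\infty}$ algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nonlinear $\W_{1+\infty}$ algebra depends on nonzero numbers $h_1,h_2,h_3$ with sum zero and on a number $m$. We classify the irreducible modules of its simple quotient for all values of these parameters, including the rational points where several truncations meet. A series $\psi(u)$ is the highest weight of such a module if and only if, for every expression $m=\nu_1h_1+\nu_2h_2+\nu_3h_3$ with nonnegative integers $\nu_i$, it is a product of factors $(u-x-h_i)/(u-x)$ in which $h_i$ occurs $\nu_i$ times. At most four expressions need to be tested.
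\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Many chiral algebras of two-dimensional conformal field theory become, after a free boson is added, quotients of one vertex algebra. This is the nonlinear $\W_{1+\infty}$ algebra, which has one generating field of each weight $1,2,3,\dots$ (see \cite{GG,P1,L}). Its quotients include the $\W_N$ algebras, the parafermion algebras of $sl_2$, and the corner algebras of Gaiotto and Rap\v c\'ak \cite{GR,CL}. We denote it by $\W_m$. Its parameters, taken up to a common scalar, are complex numbers
\[
h_1,\ h_2,\ h_3,\ m\qquad\mbox{with}\qquad h_1+h_2+h_3=0,\quad h_1h_2h_3\ne0 .
\]
The degenerate limits with $h_1h_2h_3=0$ are not considered in this paper.

The irreducible modules of $\W_m$ are easy to list. There is one, $L(\psi)$, for each formal series $\psi(u)=1-mu^{-1}+\cdots$. The problem is to decide which of them are modules of the simple quotient $V_m$ of $\W_m$. A null vector is known to appear for each element of
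\[
P(m)=\{\nu\in\N^3\mid \nu_1h_1+\nu_2h_2+\nu_3h_3=m\},\qquad \N=\{0,1,2,\dots\}.
\]
When $h_1/h_2$ is rational, $P(m)$ may have several minimal elements, and the corresponding null vectors need not generate the maximal ideal.

Proch\'azka and Rap\v c\'ak \cite{PR} proposed that the modules of a corner algebra with generic parameter are described by its free field realization, and tested this on examples. At rational parameters, classifications have been obtained for particular families. These include the minimal series $\W_N$ algebras \cite{A}, the parafermion algebras of $sl_2$ at positive integral level \cite{ALY}, and recently the parafermion algebras at arbitrary level \cite{AW}. For affine vertex algebras at non-admissible levels, which are closely related, see the conjectures in \cite{SYZ}.

In this paper we solve the problem for all $h_1,h_2,h_3,m$ as above. For $\nu\in\N^3$ let $Z_\nu$ be the set of functions
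\begin{equation}\label{eq_Z}
\psi(u)=\prod_{i=1}^3\prod_{k=1}^{\nu_i}\frac{u-x_{i,k}-h_i}{u-x_{i,k}},\qquad x_{i,k}\in\C .
\end{equation}
We prove (Theorem \ref{th_main}) that
\[
L(\psi)\mbox{ is a module of }V_m\iff \psi\in\bigcap_{\nu\in P(m)}Z_\nu .
\]
For irrational $h_1/h_2$ there is at most one condition, and we obtain the description expected from \cite{PR}. For rational $h_1/h_2$ the intersection is in general reducible.

The proof does not use generators of the maximal ideal. We introduce elementary moves on the zeros and poles of $\psi$, and show that they take modules of $V_m$ to modules of $V_m$. A move is fusion with a degenerate field, and an iterated residue gives a condition under which it is allowed. By repeating moves and passing to a Zariski closure we break a highest weight into independent pieces, and then argue by induction. In one family of cases the moves are not enough, and there we use modular invariance together with a recent theorem of Dong, Gao, Ren and Zhu \cite{DGRZ}. For the converse we compare the vacuum module with a one-boson Fock space. This produces enough relations in Zhu's algebra to cut out each $Z_\nu$.

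Section \ref{sect_zhu} collects the general results that we use. Section \ref{sect_W} describes $\W_m$ and the contravariant form on its modules. The moves are established in Section \ref{sect_moves}, and the modules of $V_m$ are constructed in Section \ref{sect_construct}. In Section \ref{sect_class} we show that there are no others.

\section{Zhu's algebra and modular invariance}\label{sect_zhu}

Our vertex algebras are conformal and $\N$-graded, with finite-dimensional graded pieces and with $\C\vac$ in weight zero. Modules are $\N$-graded. For homogeneous $v$ we write
\[
Y(v,z)=\sum_n v_nz^{-n-\wt v}=\sum_n v_{(n)}z^{-n-1}.
\]
Let $A(V)$ be Zhu's algebra of $V$, filtered by weight. Let $R(V)=V/C_2(V)$, where $C_2(V)$ is spanned by the vectors $u_{(-2)}v$. The maximal spectrum of $R(V)$ is the associated variety of $V$.

\begin{theorem}[\cite{Z}]\label{th_zhu}
The class of $v$ in $A(V)$ acts on the top level of a module by $v_0$. This gives a bijection between irreducible $V$-modules and irreducible $A(V)$-modules. For an ideal $I$ of $V$, the algebra $A(V/I)$ is the quotient of $A(V)$ by the image of $I$.
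\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{DGRZ}}]\label{th_dgrz}
If $V$ is simple and finitely strongly generated and $\dim A(V)<\infty$, then $\dim R(V)<\infty$.
\end{theorem}

\begin{theorem}[\cite{Z,Mi}]\label{th_mod}
Assume $\dim R(V)<\infty$, and let $\chi_1,\dots,\chi_r$ be the characters ${\rm tr}\,e^{2\pi i\tau(L_0-c/24)}$ of the irreducible modules. Then $\chi_k(-1/\tau)=\sum_l p_{kl}(\tau)\chi_l(\tau)$ for some polynomials $p_{kl}$. They are constants if $V$ is rational.
\end{theorem}

In the setting of Theorem \ref{th_mod} the numbers $c-24h$, where $h$ runs over the lowest weights of irreducible modules, are rational \cite{Mi}. Let $g(V)$ be the largest of them. Putting $\tau=iy$, we find $C>0$ such that
\begin{equation}\label{eq_growth}
\sum_k\chi_k(iy)\ \ge\ C\,e^{\pi g(V)/12y}\qquad\mbox{for small }y>0 .
\end{equation}
If $V$ is rational, putting $\tau=i/y$ gives also the opposite inequality, with another constant.

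\section{$\W_{1+\infty}$ algebra and its contravariant form}\label{sect_W}

Put $t=h_1h_2$, $\sigma=h_1h_2h_3$ and $\Gamma=\Z h_1+\Z h_2$. For a positive integer $N$ take free bosons $\phi^1,\dots,\phi^N$ with $[\phi^i_k,\phi^j_l]=-tk\,\delta_{ij}\delta_{k,-l}$, and expand
\begin{equation}\label{eq_miura}
(h_3\partial-\phi^N)\cdots(h_3\partial-\phi^1)=\sum_{k=0}^N(-1)^kU_k\,(h_3\partial)^{N-k}.
\end{equation}
The fields $U_1,\dots,U_N$ freely generate the algebra $\W(gl_N)$ \cite{FL}. It is the tensor product of a rank one Heisenberg algebra and the universal principal $\W$-algebra of $sl_N$ at level $-N-h_1/h_2$.

The structure constants in the generators $U_k$ are polynomials in $N$ \cite{P1,GRZ}. Thus there is a vertex algebra over $\C[h_1,h_2,\sigma^{-1},N]$, freely generated by $U_1,U_2,\dots$, which maps onto $\W(gl_N)$ for each positive integer $N$, bijectively in weights at most $N$. We define $\W_m$ as its specialization at $N=m/h_3$. Let $I_m$ be the maximal ideal of $\W_m$, and $V_m=\W_m/I_m$. An identity which is polynomial in $N$ holds as soon as it holds for large integers $N$. We call this {\em interpolation}.

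On a Fock module put $x_i=\phi^i_0+(i-1)h_3$. Applying (\ref{eq_miura}) to $z^{u/h_3}$, we get on the top level
\[
\prod_i(u-x_i)=\sum_k(-1)^k(U_k)_0\;u(u-h_3)\cdots(u-(N-k-1)h_3).
\]
Define
\[
\psi(u)=\prod_{i=1}^N\frac{u-x_i-h_3}{u-x_i}=\exp\Big(-\sum_{k\ge0}\pi_ku^{-k-1}\Big).
\]
Then $\pi_0=m$, and $\pi_k$ has leading term $h_3\sum_ix_i^k$. So the $\pi_k$ and the $(U_k)_0$, $k\geq1$, are related by an invertible triangular substitution which is polynomial in $N$. Ordered monomials in strong generators span Zhu's algebra, and interpolation gives
\[
A(\W_m)=\C[\pi_1,\pi_2,\dots],\qquad R(\W_m)={\rm gr}\,A(\W_m)=\C[\bar\pi_1,\bar\pi_2,\dots],
\]
with $\pi_k$ of degree $k$. The same holds over the ring of parameters.

Hence the irreducible $\W_m$-modules are the modules $L(\psi)$ with $\psi\in1-mu^{-1}+u^{-2}\C[[u^{-1}]]$. We write $|\psi\rangle$ for the top vector, $\langle\psi|$ for the projection onto it, and $\zeta_\psi(v)=\langle\psi|v_0|\psi\rangle$. Matrix coefficients between top vectors are polynomials in $N$ and the $\pi_k$, and the Fock modules give a Zariski dense set of values of these variables. So interpolation applies to such coefficients too.

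We call $\psi$ {\em good} if $L(\psi)$ is a $V_m$-module, and {\em bad} otherwise. By Theorem \ref{th_zhu}, $\psi$ is good if and only if $\zeta_\psi(I_m)=0$. This is a Zariski closed condition. The highest weight $(u-m)/u$ of $V_m$ itself is good.

Two homomorphisms come from (\ref{eq_miura}) by interpolation. The substitution $\phi^i\mapsto-\phi^{N+1-i}$ replaces the operator by its adjoint, up to sign, and gives an automorphism of $\W_m$. It shows that
\begin{equation}\label{eq_dual}
\psi(u)\mbox{ is good}\iff \psi(m-u)^{-1}\mbox{ is good}.
\end{equation}
Cutting the product in two gives $\Delta:\W_{m'+m''}\to\W_{m'}\otimes\W_{m''}$. The top vector of $L(\psi')\otimes L(\psi'')$ has highest weight $\psi'(u)\psi''(u-m')$.

We shall work with three fields. Put $\rho_i=(i-\frac12)h_3$ and
\begin{align*}
J&=-\frac1t\sum_i\phi^i,\qquad \omega=-\frac1{2t}\sum_i\big((\phi^i)^2-2\rho_i\partial\phi^i\big),\\
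W&=-\frac1{6t}\sum_i\Big((\phi^i)^3-3\rho_i\phi^i\partial\phi^i+\big(\tfrac32\rho_i^2+\tfrac18h_3^2\big)\partial^2\phi^i\Big)\\
&\qquad-\frac{h_3}{4t}\sum_{i>j}\big(\phi^i\partial\phi^j-\phi^j\partial\phi^i\big).
\end{align*}
They make sense in $\W_m$. Indeed, expanding (\ref{eq_miura}) gives $-tJ=U_1$ and
\begin{align*}
-2t\omega&=U_1^2-2U_2-(2N-1)h_3\partial U_1,\\
-6tW&=U_1^3-3U_1U_2+3U_3-\tfrac34h_3\partial(U_1^2)+3t(N-1)h_3\partial\omega+\gamma\,\partial^2U_1,
\end{align*}
where $\gamma=h_3^2\big(\frac18-\frac32(N-\frac12)(N-\frac32)\big)$. The vector $\omega$ is conformal, and we denote its modes by $L_n$. A direct calculation with the bosons gives
\begin{gather}
[J_n,J_l]=-\frac m\sigma\,n\,\delta_{n,-l},\qquad [W_0,J_n]=-nL_n+\frac m2n^2J_n,\label{eq_rel1}\\
L_1W=\frac{m^2}4\partial J,\qquad L_2W=-\Big(\frac{h_1h_2+h_2h_3+h_3h_1}2+\frac{3m^2}4\Big)J.\label{eq_rel2}
\end{gather}
Modulo the ideal generated by the $\phi^i_{-k}$ with $k\ge2$, the operator $W_{(1)}$ acts on the bosonic vacuum module as $\frac12\sum_i(\phi^i)^2\partial/\partial\phi^i$. Hence $W_{(1)}$ induces a derivation of $R(\W_m)$, and
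\begin{equation}\label{eq_R}
\bar J=-\bar\pi_1/\sigma,\qquad 2W_{(1)}\bar\pi_k=k\bar\pi_{k+1}.
\end{equation}
In particular $J$ and $W$ generate $\W_m$, also over the ring of parameters.

Now put
\[
H=W_0+\frac\sigma2\sum_{n>0}nJ_{-n}J_n,\qquad e_j=({\rm ad}\,H)^jJ_{-1},\qquad f_j=(-{\rm ad}\,H)^jJ_1 .
\]
From (\ref{eq_rel1}) we get $e_1=L_{-1}$, $f_1=L_1-mJ_1$ and
\begin{equation}\label{eq_e2}
e_2=2W_{(1)}+\frac\sigma2\sum_{n\ge0}(2n+1)J_{-n-1}J_n .
\end{equation}
For $g\in\C[z_1,\dots,z_n]$ define $e[g]$ and $f[g]$ linearly by
\[
e[z_1^{j_1}\cdots z_n^{j_n}]=e_{j_n}\cdots e_{j_1},\qquad f[z_1^{j_1}\cdots z_n^{j_n}]=f_{j_1}\cdots f_{j_n}.
\]

For $N=1$, identify the Fock module with the ring of symmetric functions by letting $J_{-n}$ be the $n$-th power sum. Then $H$ is the Laplace--Beltrami operator. If $h_1/h_2$ is irrational, its eigenvectors are the Jack functions $P_\lambda$. Up to a constant, the eigenvalue is the sum of the {\em contents} $x_1+ih_1+jh_2$ of the boxes $(i,j)\in\N^2$ of $\lambda$ (see \cite[VI.10]{Ma}, \cite{AMOS}).

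For general $N$, up to a constant, $H$ is the sum of the one-boson operators and of
\begin{equation}\label{eq_cross}
\frac{h_3}t\sum_{i>j}\sum_{n>0}n\,\phi^i_{-n}\phi^j_n .
\end{equation}
This is the action of the affine Yangian of $gl_1$ on a tensor product of Fock spaces. We need the following part of its relations. Let
\[
\varphi(u)=\prod_{i=1}^3\frac{u+h_i}{u-h_i}.
\]

\begin{theorem}[\cite{SV,MO,T}, see also \cite{P2}]\label{th_yang}
On a Fock module $[f_j,e_k]=\Psi_{j+k}$ depends only on $j+k$. The series $\Psi(u)=1+\sigma\sum_j\Psi_ju^{-j-1}$ acts on the top vector by $\psi(u)$. For $g\in\C[z]$ one has, as series in $u^{-1}$,
\[
\Psi(u)\,e[g]=e[g(z)\varphi(u-z)]\,\Psi(u),\qquad f[g]\,\Psi(u)=\Psi(u)\,f[g(z)\varphi(u-z)].
\]
\end{theorem}

By interpolation the same relations hold on every $L(\psi)$.

\begin{lemma}\label{lem_span}
The module $L(\psi)$ is spanned by the vectors $e[g]|\psi\rangle$. For each monomial $v$ in the generators of $\W_m$ and each $n\ge0$ there is a polynomial $a_{v,n}(z_1,\dots,z_n)$, with coefficients polynomial in $N$ and the $\pi_k$, such that
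\[
\langle\psi|v_n=\langle\psi|f[a_{v,n}]
\]
on every $L(\psi)$ and on every Fock module.
\end{lemma}

\begin{proof}
Commutators of $e_0,e_1$ give the $J_{-n}$, and those of $f_0,f_1$ give the $J_n$, for $n>0$. Then $H$ gives $W_0$, and (\ref{eq_rel1}) gives $L_n$ for $n\ne0$. We get $W_n$ for $n\neq0$ from (\ref{eq_rel2}) and
\[
[L_n,W_0]=2nW_n+\binom{n+1}2(L_1W)_n+\binom{n+1}3(L_2W)_n .
\]
Zero modes are given by $[L_{-1},v_1]=-(\wt v)v_0$. Since $J$ and $W$ generate $\W_m$, every mode acts on vectors of bounded degree as a universal polynomial in $H$ and the $e_j,f_j$. Now reorder the factors using Theorem \ref{th_yang}.
\end{proof}

We extend $a_{v,n}$ linearly in $v$. The lemma shows that the functionals $\langle\psi|f[a]$ separate the vectors of $L(\psi)$. Thus $L(\psi)$ is determined by the following pairing. Formulas of this kind are familiar from shuffle algebras \cite{N}.

\begin{lemma}\label{lem_gram}
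For $a,g\in\C[z_1,\dots,z_n]$, the number $\langle\psi|f[a]e[g]|\psi\rangle$ equals
\begin{equation}\label{eq_gram}
\sigma^{-n}\sum_{w\in S_n}\Res\ g(z)\,a(z_{w^{-1}(1)},\dots,z_{w^{-1}(n)})\prod_i\psi(z_i)\prod_{\substack{i<j\\ w(i)<w(j)}}\varphi(z_j-z_i).
\end{equation}
Here $\Res$ is the coefficient of $(z_1\cdots z_n)^{-1}$ in the expansion for $|z_n|\gg\dots\gg|z_1|\gg0$.
\end{lemma}

\begin{proof}
For polynomials of one variable, $[f[a],e[g]]=\sigma^{-1}\Res_u a(u)g(u)\Psi(u)$. Move the leftmost factor $e$ to the left. It pairs with one of the factors $f$, say with the one in position $w(n)$, and leaves $\Psi(z_n)$. On its way to $\langle\psi|$ this operator multiplies each of the preceding factors $f$ by $\varphi(z_n-z)$. Now use induction on $n$.
\end{proof}

The next statement is the triality of \cite{GG}, in the form that we need.

\begin{proposition}\label{prop_tri}
The vertex algebra $V_m$, its elements $J,W$, and the set of good series are unchanged by permutations of $h_1,h_2,h_3$.
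\end{proposition}

\begin{proof}
Formula (\ref{eq_gram}) is symmetric in the $h_i$. So the spaces $L(\psi)$ for different orderings are identified, together with the $e_j$, the $f_j$, and $H$ up to a constant. The formulas in the proof of Lemma \ref{lem_span} are symmetric, so the fields $J(z)$ and $W(z)$ are identified as well. This applies in particular to $V_m$. Finally, $\psi$ is good if and only if all relations among iterated products of these two fields that hold on $V_m$ hold on $L(\psi)$.
\end{proof}

In particular, if $m=Nh_i$ for a positive integer $N$, then $V_m$ is a quotient of $\W(gl_N)$ for a suitable ordering. Hence in this case
\begin{equation}\label{eq_pure}
\mbox{every good series has the form }\ \prod_{k=1}^N\frac{u-x_k-h_i}{u-x_k}.
\end{equation}

We record a rational series by its divisor. This is the element
\[
D=\sum_yD(y)q^y
\]
of the group ring of $\C$, where $D(y)$ is the order of the pole of $\psi$ at $y$, and is negative at a zero. We have $\sum D(y)=0$, and we call $m=-\sum yD(y)$ the {\em mass} of $D$. We do not distinguish between $D$ and $\psi$. The vacuum has divisor $1-q^m$.

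For rational $\psi$, (\ref{eq_gram}) is an integral over nested circles. Integrate over $z_1$, then over $z_2$, and so on. We obtain a finite sum of local residues at points $y\in(\supp D+\Gamma)^n$. Each is computed by putting $z_k=y_k+\epsilon_k$ and expanding for $|\epsilon_1|\ll\dots\ll|\epsilon_n|\ll1$. The set of points and the orders of the poles are bounded independently of $a$ and $g$. Thus the graded pieces of $L(D)$ are finite-dimensional. Moreover, since finitely many jets of $g$ can be prescribed at will, we may treat the points $y$ separately.

Call two divisors {\em separated} if no coset of $\Gamma$ meets both supports.

\begin{lemma}\label{lem_tensor}
Let $D',D''$ be separated divisors of masses $m',m''$. Then $L(D')\otimes L(q^{-m'}D'')$ is isomorphic to $L(D'+D'')$ as a $\W_{m'+m''}$-module.
\end{lemma}

\begin{proof}
The second module is a subquotient of the first. Translation of a divisor does not change the rank of (\ref{eq_gram}). So it suffices to find, inside the pairing for $D'+D''$ in degree $n$, the direct sum over $n'+n''=n$ of the tensor products of the pairings for $D'$ and $D''$.

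Write $z'=(z_1,\dots,z_{n'})$ and $z''=(z_{n'+1},\dots,z_n)$. Say that a point $y$ has shape $(n',n'')$ if its first $n'$ coordinates lie in $\supp D'+\Gamma$ and the others in $\supp D''+\Gamma$. At such a point the function
\[
\Xi=\prod_{i\le n'}\psi''(z_i)\prod_{j>n'}\psi'(z_j)\prod_{i\le n'<j}\varphi(z_j-z_i)
\]
is regular and nonzero. Given $a',g',a'',g''$, choose $a$ and $g$ which agree to high order with $a'(z')a''(z'')$ and $g'(z')g''(z'')\Xi^{-1}$ at the relevant points of this shape. Require them to vanish to high order at all other relevant points, where we include all permutations of the coordinates.

Polynomials $a$ and $g$ built for different shapes pair to zero. For the same shape, only $w\in S_{n'}\times S_{n''}$ contribute to (\ref{eq_gram}), and the result is the product of the pairings of $a',g'$ and of $a'',g''$.
\end{proof}

\section{Elementary moves on highest weights}\label{sect_moves}

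Let $\{i,j,l\}=\{1,2,3\}$. We say that the direction $i$ is {\em regular} if $h_j,h_l\notin\Z h_i$. A point $x$ is {\em free} for $D$ in the direction $i$ if
\[
D(x)+D(x+h_i)+\dots+D(x+nh_i)\ge1\qquad\mbox{for all }n\ge0 .
\]
The {\em move} at $x$ in the direction $i$ is
\[
D\ \longmapsto\ D'=D-q^x(1-q^{h_j})(1-q^{h_l}).
\]
It preserves the mass.

\begin{proposition}\label{prop_move}
If the direction is regular, $x$ is free, and $D$ is good, then $D'$ is good.
\end{proposition}

\begin{proof}
By Proposition \ref{prop_tri} we may take $i=1$. Put $y=(x,x+h_1,\dots,x+(n-1)h_1)$. For any series $\psi$ and any $x$ let
\[
\psi'(u)=\psi(u)\,\frac{(u-x)(u-x-h_2-h_3)}{(u-x-h_2)(u-x-h_3)}.
\]
We claim that for $v\in\W_m$ of weight $s$,
\begin{equation}\label{eq_shift}
\zeta_{\psi'}(v)=\sum_{n=0}^s(-1)^n\binom sn h_1^{-n}\,a_{v,n}(y).
\end{equation}
By interpolation it suffices to check this on a Fock module, with $x=x_N$. Then $\psi'$ is obtained by replacing $x_N$ by $x_N+h_2$. Let $r_n$ be the component of degree $n$ of
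\[
r=\exp\Big(\sum_{k>0}\frac{\phi^N_{-k}}{kh_1}\Big)|\psi\rangle .
\]
The operator (\ref{eq_cross}) kills $r_n$, and $r_n$ is the one-row Jack function with contents $y_1,\dots,y_n$. So $r_n$ is an eigenvector of $H$. Since $J_1r_n=h_1^{-1}r_{n-1}$, we get $f_jr_n=h_1^{-1}y_n^jr_{n-1}$, and therefore $\langle\psi|v_nr_n\rangle=h_1^{-n}a_{v,n}(y)$.

On the other hand $\phi^N_kr=-h_2r$ for $k>0$. Hence the series
\[
F(z)=\sum_{n\ge0}\langle\psi|v_nr_n\rangle z^{-n}=z^s\langle\psi|Y(v,z)r\rangle
\]
is $z^s$ times the value of the differential polynomial $v$ at
\[
\phi^i(z)=\frac{\phi^i_0}z-\delta_{iN}\frac{h_2}{z(z-1)} .
\]
So $F$ is a rational function on the sphere whose only pole is at $z=1$, of order at most $s$, and $F(0)=\zeta_{\psi'}(v)$. Thus $(1-z^{-1})^sF(z)$ is a polynomial in $z^{-1}$ whose coefficient of $z^{-s}$ is $(-1)^sF(0)$. This is (\ref{eq_shift}).

Now let $\psi$ have divisor $D$. We show that for each $n\geq1$ there is $g$ with
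\begin{equation}\label{eq_row}
\langle\psi|f[a]e[g]|\psi\rangle=a(y)\qquad\mbox{for all }a.
\end{equation}
Put $S_k=D(y_1)+\dots+D(y_k)$, so that $S_k\ge1$. Choose $g$ equal to $\epsilon_n^{S_n-1}$ to high order at $y$, and vanishing to high order at the other relevant points.

Near $y$, the function $\psi(z_k)$ is a unit times $\epsilon_k^{-D(y_k)}$. By regularity, $\varphi(z_j-z_i)$ is a unit for $j>i+1$, and a unit times $(\epsilon_{i+1}-\epsilon_i)^{-1}$ for $j=i+1$. So the term $w=1$ of (\ref{eq_gram}) begins in total degree $-n$ in the $\epsilon_k$. Every other $w$ has a descent, and its term begins in higher degree. Only degree $-n$ contributes to the residue. Hence (\ref{eq_gram}) is $a(y)$ times a nonzero constant times
\[
\Res_{\epsilon_n}\cdots\Res_{\epsilon_1}\ \epsilon_n^{S_n-1}\prod_{k=1}^n\epsilon_k^{-D(y_k)}\prod_{k=1}^{n-1}\frac1{\epsilon_{k+1}-\epsilon_k}.
\]
As $S_k\ge1$, we have $\Res_{\epsilon_k}\epsilon_k^{-S_k}(\epsilon_{k+1}-\epsilon_k)^{-1}=\epsilon_{k+1}^{-S_k}$. So the last expression is $1$. Rescaling $g$ gives (\ref{eq_row}).

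Let $v\in I_m$. Then $\langle\psi|f[a_{v,n}]=\langle\psi|v_n$ vanishes on $L(D)$. By (\ref{eq_row}), $a_{v,n}(y)=0$ for all $n$. By (\ref{eq_shift}), $\zeta_{\psi'}(v)=0$.
\end{proof}

An {\em edge} of colour $i$ at $x$ is an arrow from $x$ to $x+h_i$. Its divisor is $q^x(1-q^{h_i})$. A {\em flow} of type $\nu\in\N^3$ is a finite multiset of edges, of which $\nu_i$ have colour $i$. The set $Z_\nu$ in (\ref{eq_Z}) consists of the divisors of flows of type $\nu$.

\begin{lemma}\label{lem_flow}
Let $x$ be free for $D$ in the direction $i$. Every flow with divisor $D$ contains, for some $k\geq0$, a path of $k$ edges of colour $i$ starting at $x$, followed by an edge of some colour $j\ne i$. Translate the $k$ edges by $h_j$, and carry the last edge from $x+kh_i$ to $x+h_l$. The result is a flow of the same type with divisor $D'$.
\end{lemma}

\begin{proof}
Follow edges of colour $i$ from $x$ as far as possible. The sum of $D$ over the points visited is positive, so some edge leaves this set of points. It is not of colour $i$. This gives the path. Reordering the path so that the edge of colour $j$ comes first does not change the divisor. Translating that edge by $h_l$ then changes $D$ into $D'$.
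\end{proof}

The choice of $x$ in the next lemma is the bracketing rule from the theory of crystals.

\begin{lemma}\label{lem_rev}
Let the direction $i$ be regular, and let $D$ have mass $m\notin\N h_i$. Then there is a free point $x$ such that $D$ is good if and only if $D'$ is good.
\end{lemma}

\begin{proof}
Put $C(y)=\sum_{k\ge0}D(y-kh_i)$. On each coset of $\Z h_i$, the function $C$ starts at $0$ and is eventually constant. The final values have sum zero. Suppose that on every coset the final value is the minimum. Then all final values are $0$ and $C\ge0$. So $D=(1-q^{h_i})C$ has mass in $\N h_i$, which is excluded.

Thus on some coset $C$ has a last minimum point, say $x-h_i$. Then $x$ is free. By regularity, for $n\ge1$,
\[
\sum_{k=1}^nD'(x-kh_i)=C(x-h_i)-C(x-(n+1)h_i)-1\le-1 .
\]
This says that $m-x+h_i$ is free for the image of $D'$ under (\ref{eq_dual}). The move at this point gives the image of $D$. Now apply Proposition \ref{prop_move} in both directions.
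\end{proof}

\section{Construction of irreducible modules of $V_m$}\label{sect_construct}

Since the $h_i$ have sum zero, $P(m)$ is nonempty exactly when $m\in\Gamma$. Order $P(m)$ componentwise. It has finitely many minimal elements. If $\nu$ is minimal, then no nonzero $\nu'\le\nu$ has $\nu'\cdot h=0$. In particular some $\nu_i$ is zero. If $\nu\le\tilde\nu$ in $P(m)$, then $\tilde\nu-\nu$ is the type of a closed path, so $Z_\nu\subset Z_{\tilde\nu}$.

For a flow with edges from $y_e$ to $y_e+\eta_e$, the coordinates $\pi_k$ and their leading forms are
\begin{equation}\label{eq_power}
\pi_k(y)=\sum_e\frac{(y_e+\eta_e)^{k+1}-y_e^{k+1}}{k+1},\qquad \bar\pi_k(y)=\sum_e\eta_ey_e^k .
\end{equation}
The following finiteness argument is standard for deformed power sums, cf.\ \cite{SeV}.

\begin{lemma}\label{lem_finite}
Let $\nu$ be minimal. Then $\C[y]$ is finite over the algebra generated by the $\pi_k(y)$, and over the algebra generated by the $\bar\pi_k(y)$. In particular $Z_\nu$ is closed. Finiteness persists if $h$ is deformed over a local ring.
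\end{lemma}

\begin{proof}
Suppose $\bar\pi_k(y)=0$ for all $k\ge1$. By the Vandermonde determinant, the $\eta_e$ belonging to any one nonzero value of $y_e$ have sum zero. By minimality $y=0$. So the ideal generated by the $\bar\pi_k(y)$ contains all forms of large degree. By Nakayama's lemma this remains true over a local ring. Both assertions follow by induction on the degree.
\end{proof}

For $\ell\in\mathbb R^3_{>0}$ put
\[
c_\ell(m)=\min_{\nu\in P(m)}\ell\cdot\nu .
\]
Call $\nu$ {\em extremal} if it is the only minimizer for some $\ell$. Extremal elements are minimal. Let $\Zex(m)$ be the intersection of the $Z_\nu$ with $\nu$ extremal. It is closed and invariant under translations, it contains the vacuum, and by Lemma \ref{lem_flow} it is stable under moves at free points. We shall prove that all its elements are good.

We first break $m$ into {\em atoms}. If $h_1/h_2$ is irrational, the atoms are $h_1,h_2,h_3$. If it is rational, we rescale and permute so that
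\[
(h_1,h_2,h_3)=(a,b,-a-b)
\]
with coprime positive integers $a,b$. The atoms are then
\[
ra\quad(1\le r\le b),\qquad sb\quad(1\le s\le a),\qquad -a-b,
\]
where $ab$ is counted once.

\begin{lemma}\label{lem_atoms}
For $m\in\Gamma$ there is a unique multiset of atoms $m_1,\dots,m_d$ with sum $m$ such that $c_\ell(m)=\sum_kc_\ell(m_k)$ for all $\ell$. In the irrational case $P(m)$ has one minimal element $\nu$, and $h_i$ occurs $\nu_i$ times. In the rational case there are two possibilities.
\begin{enumerate}
\item[(A)] $m=ra+sb+jab$ with $0\le r<b$, $0\le s<a$, $j\ge0$. The atoms are $j$ copies of $ab$ and those of $ra,sb$ which are nonzero.
\item[(B)] $m=m_0-n(a+b)$ with $n\ge1$, where $m_0$ is zero or a positive atom. The atoms are $n$ copies of $-a-b$, and $m_0$ if it is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
In the irrational case $P(m)=\nu+\N(1,1,1)$ and $c_\ell(h_i)=\ell_i$, so the claim is clear.

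Case (A) is the case $m\in\N a+\N b$. A minimal element has a zero coordinate. Reducing modulo $a$ and $b$, we find that the minimal elements are
\begin{align*}
&(r+kb,\ s+(j-k)a,\ 0) &&\mbox{for }0\le k\le j,\\
&(0,\ a+b-r+s+ja,\ b-r) &&\mbox{if }r>0,\\
&(a+b-s+r+jb,\ 0,\ a-s) &&\mbox{if }s>0.
\end{align*}
Each of them is a sum of elements of the sets $P(m_k)$. This proves the formula for $c_\ell(m)$.

By the same list, a positive atom is not in $a+b+\N a+\N b$. So zero and the $a+b-1$ positive atoms are the least elements of $\N a+\N b$ in the classes modulo $a+b$. Hence every other integer $m$ is as in (B). Each $\nu\in P(m)$ then has $\nu_3\ge n$, so $P(m)=P(m_0)+(0,0,n)$. The formula follows again.

For uniqueness, note that $c_\ell(-a-b)=\ell_3$. For a positive atom, $c_\ell$ is the minimum of two linear forms. Their difference is given, up to sign, by $(b,-a,0)+k(1,1,1)$, where $k=r-b$ for $ra$ and $k=a-s$ for $sb$. These vectors are pairwise non-proportional, and each has entries of both signs. So the functions $c_\ell$ of the atoms are linearly independent.
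\end{proof}

We write $d(m)$ for the number of atoms of $m$. Call a divisor {\em split} if it is a sum of two separated divisors of nonzero masses. The divisor of a flow of minimal type is split unless all its edges lie in one coset of $\Gamma$.

\begin{lemma}\label{lem_pieces}
Let $D'+D''\in\Zex(m)$, where $D',D''$ are separated and have masses $m',m''$. Then $D'\in\Zex(m')$ and $D''\in\Zex(m'')$. The atoms of $m'$ and of $m''$ together are those of $m$.
\end{lemma}

\begin{proof}
For generic $\ell$ take a flow with divisor $D'+D''$ whose type minimizes $\ell$. Sorting its edges by cosets gives flows for $D'$ and $D''$, of types $\nu'$ and $\nu''$. Then
\[
c_\ell(m)=\ell\cdot\nu'+\ell\cdot\nu''\ge c_\ell(m')+c_\ell(m'')\ge c_\ell(m).
\]
So $\nu'$ and $\nu''$ minimize $\ell$, and $c_\ell(m)=c_\ell(m')+c_\ell(m'')$. Now use Lemma \ref{lem_atoms}.
\end{proof}

\begin{lemma}\label{lem_base}
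If $m$ is an atom, then every element of $\Zex(m)$ is good.
\end{lemma}

\begin{proof}
If $m=h_i$, then $V_m$ is the Heisenberg algebra and the modules in question are its Fock modules. By symmetry it remains to treat $m=ra$, where we recover the minimal series \cite{A}. The extremal types are $(r,0,0)$ and $(0,a+b-r,b-r)$.

Let $D=(1-q^a)\sum_{i=1}^rq^{x_i}$ lie in $\Zex(m)$. A flow of the second type contains edge-disjoint paths, possibly empty, from $x_i$ to $x_{w(i)}+a$ for some permutation $w$. Hence
\[
x_{w(i)}-x_i=\alpha_ib-\beta_i(a+b),\qquad \alpha_i,\beta_i\ge1,\quad \sum\alpha_i\le a+b,\quad\sum\beta_i\le b .
\]
The sum of $(\alpha_i,\beta_i)$ over a cycle of $w$ is a positive multiple of $(a+b,b)$. So $w$ is one cycle. After renumbering, $x_i=y+b\mu_i-(a+b)\lambda_i$ with $y\in\C$ and integers
\begin{equation}\label{eq_kac}
\mu_1<\dots<\mu_r<\mu_1+a+b,\qquad \lambda_1<\dots<\lambda_r<\lambda_1+b .
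\end{equation}
The vacuum is given by $\mu_i=\lambda_i=i$ and $y=ra$.

If no $\mu_k$ is congruent to $\mu_i+1$ modulo $a+b$, then $x_i+\Z h_3$ contains no point $x_k+a$. So $x_i$ is free in the direction $3$, which is regular, and the move increases $\mu_i$ by one. Likewise, if no $\lambda_k$ is congruent to $\lambda_i+1$ modulo $b$, then $b\geq2$, and a move in the direction $2$ increases $\lambda_i$ by one.

These moves lead from $\mu$ to any $\mu^*\ge\mu$ satisfying (\ref{eq_kac}). Indeed, if $\mu_i<\mu^*_i$ and $i$ is blocked, then the cyclically next index also falls short of its target. Not all indices are blocked, since $r<a+b$. The same applies to $\lambda$ if $r<b$, while for $r=b$ the difference $\lambda_i-i$ is constant. Thus from the vacuum we reach infinitely many translates of $D$. They are good, and so by closedness all translates of $D$ are good.
\end{proof}

\begin{lemma}\label{lem_split}
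Let $d(m)\ge2$. Then $\Zex(m)$ contains a good split divisor. If it contains a bad divisor, then it contains a bad split divisor.
\end{lemma}

\begin{proof}
{\em Case 1: the atoms of $m$ are not all equal.} Up to symmetry we are in one of the following situations. In each, $\nu$ is extremal and has two colours, the direction $i$ is regular, and $m\notin\N h_i$.
\[
\begin{array}{lll}
\mbox{irrational case} & \nu=(\nu_1,\nu_2,0) & i=3\\
\mbox{(A), } r>0 & \nu=(r,s+ja,0) & i=2\\
\mbox{(B), } m_0=ra,\ b\ge2\quad & \nu=(r,0,n) & i=2\\
\mbox{(B), } m_0=a=b=1 & \nu=(1,0,n) & i=3
\end{array}
\]
Take $D\in\Zex(m)$ and a flow of type $\nu$ for it. Apply Lemmas \ref{lem_rev} and \ref{lem_flow} indefinitely. We get a sequence of flows whose divisors lie in $\Zex(m)$ and are all good or all bad.

Let $\Phi$ be the mean position of the edges of colour $1$ minus the mean position of the other edges. In the first line each move adds $h_2/\nu_1$ or $-h_1/\nu_2$ to $\Phi$, and these numbers are independent over $\mathbb Q$. In the second and third lines, edges of colour $1$ move only to the left and the others only to the right, so $\Phi$ strictly decreases. In the last line $\Phi$ increases by $2k+1-k/n$, with $k$ as in Lemma \ref{lem_flow}. Thus $\Phi$ takes infinitely many values.

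The Zariski closure of our sequence in the space of edge positions therefore has an irreducible component $Y$ on which $\Phi$ is not constant. Then some difference of two positions is not constant on $Y$. Outside a countable union of proper closed subsets of $Y$ this difference is not in $\Gamma$, and the divisor is split. All divisors coming from $Y$ lie in $\Zex(m)$. If $D$ is good, they are all good. If $D$ is bad, they are bad on a nonempty open subset of $Y$. Taking for $D$ the vacuum, and then a bad divisor, we obtain both assertions.

\smallskip
{\em Case 2: $m$ has $d\geq2$ atoms, all equal to $\mu$.} We first show that every $D\in\Zex(m)$ which is not split is a sum
\begin{equation}\label{eq_layers}
D=D_1+\dots+D_d,\qquad D_k\in\Zex(\mu).
\end{equation}
In the irrational case, and for $\mu=-a-b$, the $D_k$ are single edges. Let $\mu=ab$. The extremal types are $(db,0,0)$ and $(0,da,0)$. After a translation we may write
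\[
D=(1-q^a)(1-q^b)G,\qquad G\in\Z((q)).
\]
Both $(1-q^a)G$ and $(1-q^b)G$ are Laurent polynomials with nonnegative coefficients. So $G(y)\le G(y+a)$ and $G(y)\le G(y+b)$, and $G(y)=d$ for large $y$. Let $G_k$ be the indicator function of $\{G\ge k\}$. Then the divisors $D_k=(1-q^a)(1-q^b)G_k$ satisfy (\ref{eq_layers}).

If such a $D$ is bad, then $q^yD_1+D_2+\dots+D_d\in\Zex(m)$ is bad for all but finitely many $y$. It is split for $y\notin\Gamma$. This proves the second assertion.

For the first assertion in the irrational case, we may assume $\mu=h_3$. Starting from the vacuum, make moves in the direction $1$ at $0,h_2,2h_2,\dots$. These points are free at the respective steps. We find that $q^y(1-q^{h_3})+q^{h_3}-q^m$ is good for $y\in\N h_2$, and hence for all $y$. Take $y\notin\Gamma$.

Now let $h$ be rational. If $\mu=-a-b$, put $N=d$ and $t'=ab$. If $\mu=ab$, put $N=db$ and $t'=-b(a+b)$. Then $V_m$ is the simple quotient of $\W(gl_N)$, with edges of colour $3$ or $1$ respectively. So it is the tensor product of a Heisenberg algebra and a simple principal $\W$-algebra $V'_m$ of $sl_N$. By the formula for the conformal vector, the $V'_m$-module belonging to edges at $x_1,\dots,x_N$ with mean $\bar x$ has
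\begin{equation}\label{eq_weight}
c-24h=N-1+\frac{12}{t'}\sum_k(x_k-\bar x)^2 .
\end{equation}
The same applies to $V_\mu$, with $d=1$.

By (\ref{eq_pure}), all good series lie in $\Zex(m)$. Suppose none of them is split. On the closed set of good $(x_1,\dots,x_N)$ the differences $x_k-x_l$ then lie in $\Gamma$, so this set has dimension at most one. Since $A(V_m)=\C[J]\otimes A(V'_m)$, we get $\dim A(V'_m)<\infty$. By Theorem \ref{th_dgrz}, the estimate (\ref{eq_growth}) applies to $V'_m$.

The algebra $V'_\mu$ is $\C$, or the minimal series algebra of $sl_b$ at level $-b+b/(a+b)$. The latter is rational and has finite-dimensional $R(V'_\mu)$ \cite{A}. Put $g_0=g(V'_\mu)$. By (\ref{eq_layers}) and Lemma \ref{lem_base}, every irreducible $V_m$-module is a subquotient of a tensor product of $d$ irreducible $V_\mu$-modules. The character of a Fock module is asymptotic to $y^{1/2}e^{\pi/12y}$ at $\tau=iy$. So every irreducible character of $V'_m$ is
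\[
O\big(y^{(d-1)/2}\,e^{\pi(d-1+dg_0)/12y}\big)\qquad(y\to0).
\]
As $d\geq2$, comparison with (\ref{eq_growth}) gives
\begin{equation}\label{eq_strict}
g(V'_m)<d-1+dg_0 .
\end{equation}
(A similar use of the power of $y$ contributed by a free boson occurs in \cite{DGRZ}.)

If $\mu=-a-b$, then $g_0=0$, and (\ref{eq_weight}) for the vacuum contradicts (\ref{eq_strict}).

Let $\mu=ab$. For a module of $V_\mu$, the $x_k$ are distinct and differ by integers, as is seen from $(1-q^b)G$ with $d=1$. So (\ref{eq_weight}) gives $g_0\le b-1-(b^2-1)/(a+b)$. Now start from the vacuum of $V_m$. The least point of the support of $G$ is free in the direction $3$, and the move there lowers $G$ by one at that point. By repeating this we reach $G=d\,q^T/(1-q)$ for a large $T$. This good divisor has $d$ edges at each of $T,\dots,T+b-1$. By (\ref{eq_weight}),
\[
g(V'_m)\ge db-1-d\,\frac{b^2-1}{a+b}\ge d-1+dg_0 .
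\]
This again contradicts (\ref{eq_strict}).
\end{proof}

\begin{proposition}\label{prop_suff}
If $m\in\Gamma$, then every element of $\Zex(m)$ is good. If $m\notin\Gamma$, then every series is good.
\end{proposition}

\begin{proof}
Let $m\in\Gamma$. We use induction on $d(m)$. For $d(m)=0$ there is only the vacuum, and for $d(m)=1$ we have Lemma \ref{lem_base}. Let $d(m)\ge2$.

Suppose $D'+D''\in\Zex(m)$ is good and split, with masses $m',m''$. By Lemma \ref{lem_pieces} and induction, $L(D')\otimes L(q^{-m'}D'')$ is a module of $V_{m'}\otimes V_{m''}$. It is faithful, because this vertex algebra is simple. By Lemma \ref{lem_tensor} it is killed by $I_m$. So $\Delta$ induces a homomorphism $V_m\to V_{m'}\otimes V_{m''}$. Using induction again, we conclude that
\begin{equation}\label{eq_sum}
\mbox{every element of }\Zex(m')+\Zex(m'')\mbox{ is good.}
\end{equation}
By Lemma \ref{lem_split} this holds for at least one pair $m',m''$. In particular all the divisors
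\begin{equation}\label{eq_standard}
\sum_{k=1}^{d(m)}q^{y_k}(1-q^{m_k}),\qquad y_k\in\C,
\end{equation}
are good, where the $m_k$ are the atoms of $m$.

Suppose $\Zex(m)$ contains a bad divisor. By Lemma \ref{lem_split} it contains a bad split one. Let $m',m''$ now be its masses. By Lemma \ref{lem_pieces}, a divisor (\ref{eq_standard}) with the $y_k$ in different cosets is split with the same masses. It is good and lies in $\Zex(m)$. So (\ref{eq_sum}) holds for this pair, which is a contradiction.

Now let $m\notin\Gamma$. We may assume that the direction $3$ is regular. We claim that
\[
\sum_{k=1}^nq^{y_k}(1-q^{h_2})+q^{nh_2}-q^m
\]
is good for all $n$ and $y_k$. For $n=0$ this is the vacuum. Assume the claim for $n$, and take all $y_k\notin\Gamma$. Make moves in the direction $3$ at $nh_2,\ nh_2+h_1,\ nh_2+2h_1,\dots$. By regularity these points are free at the respective steps. We obtain the claim for $n+1$ with $y_{n+1}\in nh_2+\N h_1$. It follows in general by closedness. Finally, $\pi_1,\dots,\pi_n$ are algebraically independent on the $n$-th family. So the good series are dense.
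\end{proof}

\section{Classification of irreducible modules of $V_m$}\label{sect_class}

We now show that the modules just constructed are all the irreducible modules. Fix $m\in\Gamma$ and a minimal element $\nu$ of $P(m)$. By Proposition \ref{prop_tri} we may assume $\nu=(\nu_1,\nu_2,0)$.

We deform the parameters. Keep $h_1$ fixed, replace $h_2$ by a variable $\kappa$, and put
\[
h_3=-h_1-\kappa,\qquad m=\nu_1h_1+\nu_2\kappa .
\]
Let $\OO$ be the local ring of $\C[\kappa]$ at the original value of $h_2$. Write $\W_\OO,A_\OO,R_\OO$ for the objects of Section \ref{sect_W} over $\OO$, and $\zeta:\W_\OO\to A_\OO$ for the projection. Let $b(n)$ be the number of partitions of $n$ which do not contain the box $(\nu_1,\nu_2)$. The role of these partitions for deformed power sums is known from \cite{SeV}.

\begin{lemma}\label{lem_E}
There are graded $\OO$-submodules $K\subset E\subset\W_\OO$ with the following properties.
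\begin{enumerate}
\item[1)] The projection $E\to R_\OO$ is an isomorphism.
\item[2)] $E_n/K_n$ is free of rank at most $b(n)$.
\item[3)] Every specialization of an element of $K$ lies in the maximal ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the vectors
\[
\iota(g)=e\Big[g(z)\prod_i(z_i-h_3)\Big]\vac,\qquad g\in\OO[z_1,\dots,z_n].
\]
Their span is stable under $e_1-h_3e_0$ and $e_2-h_3e_1$. We have $e_1=L_{-1}$, and $J_0=0$ on $\W_\OO$. By (\ref{eq_R}) and (\ref{eq_e2}), the first operator acts on $R_\OO$ as multiplication by $\bar\pi_1/t$, and the second as the derivation $\bar\pi_k\mapsto k\bar\pi_{k+1}$. Their commutators give multiplication by every $\bar\pi_k$. So the $\iota(g)$ span $R_\OO$. Let $E$ be spanned by vectors $\iota(g)$ lifting the monomials in the $\bar\pi_k$.

Let $K\subset E$ be the common kernel of the functionals $\langle0|f[a]$. Then $E_n/K_n$ is torsion free, hence free, and 3) follows from Lemma \ref{lem_span}.

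To bound the rank, take $\kappa$ generic. We have
\[
(u-h_3)\,\frac{u-m}u=(u-m)\,\frac{u-h_3}u .
\]
By Lemma \ref{lem_gram}, $\langle0|f[a]\,\iota(g)\rangle$ therefore equals the pairing of $\langle0|f[a]$ with
\[
e\Big[g(z)\prod_i(z_i-m)\Big]\vac
\]
in the one-boson Fock module with $x_1=0$. By the Pieri rule, $e_j$ adds a box to a Jack function, with coefficient equal to that of $e_0$ times the $j$-th power of the content. So the coefficient of $P_\lambda$ in the last vector is divisible by $\prod_{(i,j)\in\lambda}(ih_1+j\kappa-m)$. This vanishes when $\lambda$ contains $(\nu_1,\nu_2)$. Hence the rank is at most $b(n)$.
\end{proof}

Formulas (\ref{eq_power}), for flows of type $\nu$, define homomorphisms
\[
\beta:A_\OO\to\OO[y],\qquad \bar\beta:R_\OO\to\OO[y].
\]

\begin{lemma}\label{lem_kernel}
We have $\zeta(K)=\ker\beta$, and the image of $K$ in $R_\OO$ is $\ker\bar\beta$.
\end{lemma}

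\begin{proof}
If $\kappa/h_1$ is irrational, then $\Zex(m)=Z_\nu$, and this set consists of good series by Proposition \ref{prop_suff}. So $\zeta(K)\subset\ker\beta$. Taking leading forms, we see that the image of $K$ in $R_\OO$ lies in $\ker\bar\beta$.

The rank of $\bar\beta$ in degree $n$ is at least the rank of the same substitution at $\kappa=-h_1$. There the $\bar\pi_k(y)$ are multiples of the supersymmetric power sums in $\nu_1+\nu_2$ variables. The algebra that they generate has a basis of hook Schur functions, and there are $b(n)$ of these in degree $n$ \cite{BR}. So $\bar\beta$ has rank at least $b(n)$ in degree $n$. Consequently $\beta$ has rank at least $b(0)+\dots+b(n)$ on the elements of degree at most $n$.

By Lemma \ref{lem_E}, $\zeta:E\to A_\OO$ is an isomorphism of filtered modules, and $E_{\le n}/K_{\le n}$ is free of rank at most $b(0)+\dots+b(n)$. Hence $\beta\zeta$ is injective on $E_{\le n}/K_{\le n}$. In the same way $\bar\beta$ is injective on $E_n/K_n$.
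\end{proof}

We return to the original parameters and state the classification.

\begin{theorem}\label{th_main}
Let $h_1,h_2,h_3$ be nonzero complex numbers with sum zero, and let $m\in\C$. The irreducible modules of the simple quotient $V_m$ of the $\W_{1+\infty}$ algebra are exactly the modules
\[
L(\psi),\qquad \psi\in\bigcap_{\nu\in P(m)}Z_\nu .
\]
If $P(m)$ is empty, every $\psi\in1-mu^{-1}+u^{-2}\C[[u^{-1}]]$ occurs. It suffices to take the intersection over the extremal $\nu$, and there are at most four of these.
\end{theorem}

\begin{proof}
The case $P(m)=\emptyset$ is part of Proposition \ref{prop_suff}. Let $m\in\Gamma$, let $\psi$ be good, and let $\nu$ be minimal. Specializing $\kappa$ and evaluating at $\psi$ gives a homomorphism $A_\OO\to\C$. It kills $\zeta(K)$, which is $\ker\beta$ by Lemma \ref{lem_kernel}. By Lemma \ref{lem_finite}, $\OO[y]$ is finite over $\beta(A_\OO)$. So the homomorphism extends to $\OO[y]$. The values of the $y_e$ give a flow of type $\nu$ with highest weight $\psi$.

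Thus every good series lies in $Z_\nu$ for all minimal $\nu$, hence for all $\nu\in P(m)$. Conversely $\bigcap_\nu Z_\nu\subset\Zex(m)$, and $\Zex(m)$ consists of good series by Proposition \ref{prop_suff}.

Finally, consider the list of minimal elements in the proof of Lemma \ref{lem_atoms}. Those in its first line lie on a segment, so only two of them can be extremal. This gives the bound four in case (A). In case (B) there are at most two minimal elements, and in the irrational case there is one.
\end{proof}

The same relations determine the associated variety.

\begin{corollary}\label{cor_var}
Let $m\in\Gamma$ have atoms $m_1,\dots,m_d$. Then $V_m$ is finitely strongly generated. Its associated variety is the set of points
\[
\bar\pi_k=m_1y_1^k+\dots+m_dy_d^k\quad(k\ge1),\qquad y\in\C^d .
\]
In particular it is irreducible of dimension $d$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem_kernel}, $R(V_m)$ is a quotient of $\bar\beta(R_\OO)$. This algebra is finitely generated, by Lemma \ref{lem_finite} and the Artin--Tate lemma.

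By (\ref{eq_R}), the coordinates $\bar\pi_k$ do not depend on the ordering of the $h_i$. As in the proof of the theorem, a point of the variety has the form $\bar\pi_k=\sum_e\eta_ey_e^k$ for every minimal type. The measure $\sum_e\eta_e\delta_{y_e}$ is determined by its moments, so it does not depend on the type. Its nonzero point masses $\mu_j$ therefore satisfy $c_\ell(m)=\sum_jc_\ell(\mu_j)$. By Lemma \ref{lem_atoms}, their atoms together are $m_1,\dots,m_d$. So the point has the stated form.

Conversely, let $v\in I_m$ be homogeneous. Then $\zeta_\psi(v)$ vanishes on the divisors (\ref{eq_standard}). Its terms of degree $\wt v$ in $y$ show that the image of $v$ in $R(\W_m)$ vanishes at the stated points.
\end{proof}

\begin{remark}\rm
1) Arakawa and Moreau \cite{AM} conjectured that the associated variety of a simple, finitely strongly generated vertex operator algebra is equidimensional. Corollary \ref{cor_var} confirms this for the algebras $V_m$.

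2) The set of highest weights can be larger than $\Zex(m_1)+\dots+\Zex(m_d)$. Take $h=(3,1,-4)$ and $m=-2$, which correspond to the parafermion algebra of $sl_2$ at level $-2/3$. The atoms are $2$ and $-4$, and the extremal types are $(0,2,1)$ and $(2,0,2)$. The function
\[
\psi(u)=\frac{(u-1)(u-3)(u-10)}{u(u-7)(u-9)}
\]
is good, because of the two flows
\[
0\to1,\quad 9\to10,\quad 7\to3\qquad\mbox{and}\qquad 0\to3,\quad 7\to10,\quad 9\to5\to1 .
\]
The first is its only flow of type $(0,2,1)$. Its edges of colour $2$ are at distance $9$, whereas by (\ref{eq_kac}) the two edges of an element of $\Zex(2)$ are at distance $1$, $2$ or $5$.
\end{remark}

We end with two questions that our method leaves open.
\begin{enumerate}
\item[1)] Theorem \ref{th_main} determines $A(V_m)$ modulo its nilradical. Is $A(V_m)$ defined, as an algebra, by the relations of Lemma \ref{lem_kernel} for the various minimal $\nu$?
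\item[2)] Is there a similar description for the simple quotients of the $\W_\infty$ algebra with generators of even weights? Our moves rest on Theorem \ref{th_yang}, for which a substitute would be needed.
\end{enumerate}

\end{document}
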